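\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{The}{Theorem}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cla}[Def]{Claim}
\newtheorem{Prob}{Problem}

\newcommand{\OO}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Ob}{\mathbf{O}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\la}{\lambda}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\pr}{\mathrm{pr}}

\title{On Representations of $p$-adic Groups with a Combinatorial Branching Law}
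\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We restrict an irreducible smooth representation of a reductive $p$-adic group to a compact open subgroup, and determine when the result resembles the Grassmann representation of $\GL_n(\OO)$. The answer depends only on the wave front set. If this set consists of spherical nilpotent orbits, then the multiplicities are bounded and the number of constituents of level at most $\ell$ has the order of magnitude of a power of $\ell$. The constituents are then labelled, with bounded ambiguity, by generalized partitions which give their dimensions up to a bounded factor. In every other case the number of distinct constituents grows exponentially with the level. For $\GL_n$ the first case is also characterized by boundedness of the multiplicities.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

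\subsection{Outline}
Let $F$ be a finite extension of $\mathbb{Q}_p$, with valuation ring $\OO$, uniformizer $\varpi$ and residue field of size $q$. Let $G$ be the group of $F$-points of a connected reductive $F$-group, $\g$ its Lie algebra and $K$ a compact open subgroup. A nonzero smooth complex representation $\pi$ of $G$ of finite length splits under $K$, with finite multiplicities, as
\begin{equation}\label{branching}
\pi|_K=\bigoplus_{\tau\in\mathrm{Irr}(K)} m(\tau)\,\tau .
\end{equation}
Choose a small $K$-stable $\OO$-lattice $\kk\subset\g$ and put $K_\ell=\exp(\varpi^\ell\kk)$. The \emph{level} of $\tau$ is the least $\ell\ge0$ for which $K_\ell$ acts trivially. Another choice of $\kk$ shifts all levels by a bounded amount. We measure the complexity of \eqref{branching} by the number $n_\ell(\pi)$ of distinct constituents of level at most $\ell$, and by the dimension of the Hecke algebra
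\[
\HH_\ell(\pi)=\End_K(\pi^{K_\ell}).
\]

The model of a simple branching law is the Grassmann representation of $\GL_n(\OO)$, on locally constant functions on the variety of $m$-planes in $F^n$, $m\le n/2$. It is multiplicity free, its constituents are indexed by partitions with at most $m$ parts, and $\binom{\ell+m}{m}$ of them factor through $\GL_n(\OO/\varpi^\ell)$ \cite{BO1,BO2}. Bader and Onn contrast this with the space of complete flags, whose decomposition depends on the residue field, and ask what happens for other groups \cite[\S6]{BO2}.

In this paper we find all representations, of all groups $G$, which behave like the model. Say that $\pi$ is of \emph{Grassmann type} if $(\ad x)^4=0$ for every $x$ in its wave front set. By a theorem of Panyushev this means that the wave front set consists of spherical orbits. Our main result (Theorem \ref{main}) is the following dichotomy.
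\begin{enumerate}
\item[(a)] If $\pi$ is of Grassmann type, then the multiplicities $m(\tau)$ are bounded, and both $n_\ell(\pi)$ and $\dim\HH_\ell(\pi)$ have order of magnitude $\ell^r$, for an explicit integer $r$. The constituents are labelled by generalized partitions $\la$, boundedly many for each $\la$. Their dimensions have order of magnitude $q^{\sum d_i\la_i}$, where the $d_i$ are read off from the restricted root system.
\item[(b)] If $\pi$ is not of Grassmann type, then $n_\ell(\pi)$ grows exponentially in $\ell$.
\end{enumerate}
There is no assumption on $p$, on the depth of $\pi$, or on the splitting of $G$. For $G=\GL_n(F)$ we also show that the multiplicities are unbounded in case (b) (Theorem \ref{gln}).

\subsection{Context of the problem}
Branching laws to $K$ have been worked out in low rank and for special families. Casselman treated $\GL_2$ \cite{Ca}, and Nevins $\mathrm{SL}_2$ (see \cite{Ne} and its references). The unramified principal series of $\GL_3$ was analysed by Campbell and Nevins \cite{CN} and by Onn and Singla \cite{OS}; for recent work on the principal series of $\GL_3$ see \cite{Par}. In higher rank there are the Grassmann representations \cite{Hi,BO1,BO2} and Savin's description of the $K$-types of minimal representations \cite{Sa}. Aizenbud and Avni bounded the multiplicities for compact $p$-adic symmetric pairs \cite{AA}. Kionke and Klopsch attached zeta functions to decompositions such as \eqref{branching} \cite{KK}, and Corollary \ref{zeta} decides when their abscissa of convergence is zero.

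For real groups the $K$-spectrum is governed by functions on the associated variety \cite{Vo}, where spherical orbits are a familiar source of small multiplicities. In the $p$-adic case the link with nilpotent orbits is the germ expansion of Howe and Harish-Chandra \cite{Ho1,HC}. Its use for branching goes back to Howe \cite{Ho1,Ho2}, and was developed in \cite{MW,Ne,HV}. For $\GL_n$, the upper bounds in (a) can already be extracted from \cite{Ho1} and \cite{BO1}, because each spherical orbit comes from a Grassmannian. For other groups this is no longer so, and a spherical orbit need not come from any flag variety. We know of no earlier statement of the dichotomy.

The proof borrows Kostant's cascade of orthogonal roots \cite{Ko} and the method of the local structure theorem \cite{BLV}. The invariant used in \S\ref{lower} is the kind of obstruction to sphericity found in \cite{Pa}. The new step is to write the square of a multiplicity as a product of two volumes, and to show that on a spherical orbit these obey reciprocal bounds.

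The results are estimates, with constants that depend on $\pi$ and $K$. We do not obtain exact multiplicities, and we do not treat local fields of positive characteristic.

\subsection{Content of the paper}
Section \ref{orbits} expresses multiplicities through measures of nilpotent orbits. Section \ref{coordinates} constructs coordinates on a spherical orbit and estimates volumes in them. Section \ref{upper} turns these estimates into upper bounds. Section \ref{passage} supplies the lower bounds and assembles the main theorem. Section \ref{applications} treats flag varieties and $\GL_n$, and lists some open problems.

We write $X\lesssim Y$ if $X\le cY$ for a constant $c$ that depends only on data which have been fixed, and $X\asymp Y$ if also $Y\lesssim X$. Algebraic groups and their orbits are set in bold. We fix an ultrametric norm on $\g$ with nonzero values in $q^{\mathbb Z}$.

\section{Multiplicities associated to nilpotent orbits}\label{orbits}

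\subsection{The germ of a representation}
Fix a nondegenerate invariant symmetric form $\kappa$ on $\g$ and a nontrivial additive character $\psi$ of $F$. They define a Fourier transform on $\g$ and a dual $\mathfrak a^\perp$ for each lattice $\mathfrak a$.

Let $\Ob$ be a geometric nilpotent orbit which has an $F$-point. The symplectic form $([a,x],[b,x])\mapsto\kappa(x,[a,b])$ defines a measure $\mu_\Ob$ on $\Ob(F)$. It is finite on bounded sets \cite{Ra}, and
\begin{equation}\label{homog}
\mu_\Ob(tB)=|t|^{\frac12\dim\Ob}\mu_\Ob(B)\qquad(t\in F^\times).
\end{equation}
The set $\Ob(F)$ is a finite union of $G$-orbits $\Oc$. Each of them is Zariski dense in $\Ob$ and stable under multiplication by squares. Let $\mu_\Oc$ be the restriction of $\mu_\Ob$ to $\Oc$.

By \cite{Ho1,HC} there are constants $c_\Oc$ such that, for locally constant $f$ supported near $0$,
\begin{equation}\label{germ}
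\mathrm{tr}\,\pi(f\circ\log)=\mu_\pi(\hat f),\qquad \mu_\pi=\sum_\Oc c_\Oc\,\mu_\Oc .
\end{equation}
Let $\Sigma(\pi)=\{\Oc\mid c_\Oc\ne0\}$. The closure of the union of these orbits is the \emph{wave front set}. We order rational orbits by inclusion of their $p$-adic closures.

The \emph{height} of a nilpotent element $x$ is the largest $h$ with $(\ad x)^h\neq0$ (and is $0$ for $x=0$). An orbit $\Ob$ is \emph{spherical} if a Borel subgroup, over the algebraic closure, has a dense orbit on it. Panyushev proved that $\Ob$ is spherical if and only if its elements have height at most $3$ \cite{Pa}.

\subsection{The orbit method}
Take $\kk$ so small that $[\kk,\kk]\subset p^2\kk$, that $K_0\subset K$, and that \eqref{germ} holds for functions supported in $\kk$. We are free to shrink it further. Put $H=\exp(2\kk)$ and $L=(2\kk)^\perp$.

We use the orbit method in the following form (\cite{Ho2}; see \cite[\S2]{JZ}, which includes $p=2$). There is a bijection $\Omega\mapsto\tau_\Omega$ from the $K_0$-orbits on $\g/\kk^\perp$ to $\mathrm{Irr}(K_0)$ such that
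\begin{equation}\label{kirillov}
\mathrm{tr}\,\tau_\Omega(\exp w)=|\Omega|^{-1/2}\sum_{x\in\Omega}\psi(\kappa(x,w))\qquad(w\in2\kk).
\end{equation}
Moreover, for $x$ representing a point of $\Omega$,
\begin{equation}\label{size}
|\Omega|=\bigl[\kk:\{w\in\kk\mid [w,x]\in\kk^\perp\}\bigr].
\end{equation}
Put $M(\Omega)=\dim\Hom_H(\tau_\Omega,\pi)$.

\begin{Cla}\label{formula}
$M(\Omega)=|\Omega|^{1/2}\mu_\pi(x+L)$ for any $x$ representing a point of $\Omega$.
\end{Cla}

\begin{proof}
Let $f$ be the complex conjugate of \eqref{kirillov} on $2\kk$, extended by zero and divided by the volume of $2\kk$. The left side of \eqref{germ} is then $M(\Omega)$, and $\hat f=|\Omega|^{-1/2}\sum_{x\in\Omega}\mathbf 1_{x+L}$. Now use the $K_0$-invariance of $\mu_\pi$.
\end{proof}

Say that $\tau\in\mathrm{Irr}(K)$ and $\Omega$ are \emph{linked} if $\Hom_H(\tau_\Omega,\tau)\ne0$.

\begin{Cla}\label{linked}
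Each $\tau$ is linked to at least one and to boundedly many $\Omega$, and conversely. For a linked pair and $x$ representing a point of $\Omega$,
\[
\dim\tau\asymp|\Omega|^{1/2},\qquad q^{\mathrm{level}(\tau)}\asymp\max(1,\|x\|).
\]
Furthermore $M(\Omega)\asymp\sum m(\tau)$, the sum being over the $\tau$ linked to $\Omega$.
\end{Cla}

\begin{proof}
The group $H$ has finite index in $K$ and in $K_0$. By Frobenius reciprocity, restriction to $H$ and induction from $H$ send irreducible representations to representations of bounded length. This gives everything except the level. For large $\ell$ the group $K_\ell$ lies in $H$ and is normal in $K$, so it acts trivially on $\tau$ exactly when it does on $\tau_\Omega$. By \eqref{kirillov} this happens exactly when $x\in\varpi^{-\ell}\kk^\perp$.
\end{proof}

A \emph{class} is a subset of $\g$ of the form $\CC=\Ad(K_0)(x+L)$. Each $\Omega$ lies in one class, each class contains boundedly many $\Omega$, and the number of $L$-cosets in $\CC$ is comparable to $|\Omega|$. Thus
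\begin{equation}\label{product}
|\Omega|\,\mu_\Ob(x+L)^2\asymp \mu_\Ob(\CC)\,\mu_\Ob(x+L)=:v_\Ob(\CC),
\end{equation}
and Claim \ref{formula} gives
\begin{equation}\label{square}
M(\Omega)^2\lesssim\sum_\Ob v_\Ob(\CC),
\end{equation}
where $\Ob$ runs over the geometric orbits that contain a member of $\Sigma(\pi)$.

\section{Coordinates on a spherical orbit}\label{coordinates}

\subsection{The cascade}
Fix a maximal split torus $A\subset G$, with restricted root system $\Phi$ and a choice of positive roots. Let $N$ be the corresponding maximal unipotent subgroup and $P_0^-$ the minimal parabolic subgroup opposite to it.

Define a forest $I$ whose nodes are irreducible subsystems $\Phi_i\subset\Phi$. The initial nodes are the irreducible components of $\Phi$. If $\theta_i$ is the highest root of $\Phi_i$, the children of $i$ are the irreducible components of $\{\alpha\in\Phi_i\mid\alpha\perp\theta_i\}$. The roots $\theta_i$ are mutually orthogonal. Let $\s_i$ be the Lie algebra generated by the root spaces of $\Phi_i$. It is an $F$-simple ideal in a Levi subalgebra, and we denote its connected group by $\mathbf S_i$. The $\s_i$ for initial $i$ are the isotropic simple ideals of $\g$, so their sum contains every nilpotent element of $\g$.

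Fix a node and drop it from the notation. Since $\theta$ has maximal length in its subsystem, the coroot $\theta^\vee$ defines a grading
\[
\s=\s(-2)\oplus\s(-1)\oplus\s(0)\oplus\s(1)\oplus\s(2),\qquad \s(2)=\g_\theta .
\]
Write $x_k$ for the components of $x\in\s$, and set
\[
d=\dim\s(2)+\tfrac12\dim\s(1).
\]
Let $\s'\subset\s(0)$ be the sum of the algebras attached to the children. It centralizes $\s(\pm2)$, since $\theta+\alpha$ is too long to be a root when $\alpha\perp\theta$. Its orthogonal complement $\s''$ in $\s(0)$ is an ideal which is the sum of a centre and an anisotropic algebra. In particular every nilpotent element of $\s$ that lies in $\s(0)$ and is $F$-rational belongs to $\s'$.

Every nonzero $e\in\s(2)$ lies in an $\mathfrak{sl}_2$-triple $(e,\theta^\vee,f)$. Indeed, the Jacobson--Morozov theorem gives a triple with $f\in\g_{-\theta}$. The element $[e,f]$ is split and centralizes $A$, so it lies in $\mathrm{Lie}(A)$, where the invariance of $\kappa$ identifies it with $\theta^\vee$. It follows that the polynomial
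\[
\Delta(e)=\det\bigl(\ad e:\s(-1)\to\s(1)\bigr)\cdot\det\bigl((\ad e)^2:\s(-2)\to\s(2)\bigr)
\]
has no nonzero $F$-rational zero.

Let $\mathbf U=\exp(\s(-1)+\s(-2))$. If $\Delta(x_2)\ne0$, solving two linear equations in turn gives a unique $u(x)\in\mathbf U$ such that $y=\Ad(u(x))^{-1}x$ satisfies
\begin{equation}\label{normal}
y_1=0,\qquad [y_2,y_0]=0 .
\end{equation}
Let $\rho(x)$ be the $\s'$-component of $y_0$, and put
\[
\beta(x)=\bigl(x_2,\,u(x),\,\rho(x)\bigr)\in\s(2)\times\mathbf U\times\s'.
\]
The map $\beta$ is equivariant for the group $\mathbf S(0)$ with Lie algebra $\s(0)$, and for the centralizer of $A$. The group $\mathbf U$ translates $u(x)$ and fixes $x_2$ and $y_0$. The maps $u$ and $\rho$ are homogeneous of degrees $0$ and $1$. Since $[x_2,\s(-2)]$ is orthogonal to $\s'$, only the first of the two linear equations affects $\rho$, and so $\Delta(x_2)\rho(x)$ is a polynomial in $x$.

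\begin{Lem}\label{lipschitz}
Fix $C$. On the cone $\{x\in\s\mid 0<\|x\|\le C\|x_2\|\}$ the element $u(x)$ stays in a compact set, $\|\rho(x)\|\lesssim\|x\|$, and
\[
\|\rho(x)-\rho(x')\|\lesssim\|x-x'\|,\qquad \|\log u(x)-\log u(x')\|\lesssim\frac{\|x-x'\|}{\|x\|}.
\]
\end{Lem}

\begin{proof}
The elements of norm one in the cone form a compact open set on which $\rho$ and $\log u$ are analytic, hence bounded and Lipschitz. Homogeneity gives the first two assertions. These imply the other two when $\|x-x'\|\ge\|x\|$. Otherwise $\|x'\|=\|x\|$, and we rescale both points to norm one.
\end{proof}

\subsection{One step of the reduction}
The next proposition is the only place where sphericity is used.

\begin{Pro}\label{step}
Let $\Ob\ne\{0\}$ be a spherical nilpotent $\mathbf S$-orbit with an $F$-point. Then $\rho$ maps a dense open subset of $\Ob$ onto a spherical nilpotent orbit $\Ob'$ of $\s'$, with $\dim\Ob=2d+\dim\Ob'$. For every Borel set $E\subset\s(2)\times\mathbf U(F)\times\s'$,
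\[
\mu_\Ob(\beta^{-1}E)\lesssim\int_E\|x_2\|^{\,d-\dim\s(2)}\,dx_2\,du\,d\mu_{\Ob'} .
\]
\end{Pro}

\begin{proof}
The parabolic subgroup $\mathbf S(0)\mathbf U$ contains a Borel subgroup of $\mathbf S$, so it has a dense orbit $\Ob^\circ$ on $\Ob$. The set $\Ob(F)$ spans $\s$, so $\Delta(x_2)$ does not vanish identically on $\Ob$. Being a semi-invariant, it vanishes nowhere on $\Ob^\circ$.

The image $\Ob'$ of $\Ob^\circ$ under $x\mapsto y_0$ is a single $\mathbf S(0)$-orbit, on which a Borel subgroup has a dense orbit. Scalars preserve $\Ob$, hence $\Ob^\circ$ and $\Ob'$. So $\Ob'$ is nilpotent. It has an $F$-point and therefore lies in $\s'$. Thus $\rho(x)=y_0$ on $\Ob^\circ$.

Let $y\in\Ob^\circ(F)$ satisfy \eqref{normal}. Put $e=y_2$, complete it to a triple $(e,\theta^\vee,f)$, and set
\[
\qq=\{a\in\s(0)\mid[a,e]=0\},\qquad \mm=\s(-2)\oplus\s(-1)\oplus[e,\s(-2)].
\]
Then $\mm\oplus\qq$ is the Lie algebra of $\mathbf S(0)\mathbf U$, so $a\mapsto[a,y]$ maps it onto $T_y\Ob$. The kernel is the radical of the form $\omega(a,b)=\kappa(y,[a,b])$ on $\mm\oplus\qq$. This form has three properties.
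\begin{enumerate}
\item $\omega(\mm,\qq)=0$. Indeed, $\mm=[f,\s]$ is orthogonal to the centralizer $\qq\oplus\s(-1)\oplus\s(-2)$ of $f$, and this centralizer contains $[\qq,y]=[\qq,y-e]$.
\item On $\mm$ the form is nondegenerate, with Pfaffian depending only on $e$. Indeed, $\s(-2)$ is $\omega$-orthogonal to $\s(-2)\oplus\s(-1)$ for reasons of degree. The pairings of $\s(-2)$ with $[e,\s(-2)]$ and of $\s(-1)$ with itself are both given by $\kappa(e,[a,b])$, and are perfect.
\item On $\qq$ the form is $\kappa(y_0,[a,b])$. Since $y_0\in\s'\subset\qq$ and $\s'$ is an ideal of $\s(0)$, this is the pullback of the symplectic form of $\Ob'$ under $a\mapsto[a,y_0]$.
\end{enumerate}
Hence $T_y\Ob$ is the orthogonal sum of $\mm$ and $T_{y_0}\Ob'$. As $\dim\mm=2d$, the dimension formula follows.

By equivariance, the differential of $\beta$ sends $[a,y]$ to
\[
\begin{cases}
(0,a,0)& a\in\s(-2)\oplus\s(-1),\\
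([a,e],0,0)& a\in[e,\s(-2)]\subset\s'',\\
(0,0,[a,y_0])& a\in\qq .
\end{cases}
\]
So $\beta:\Ob^\circ\to\s(2)\times\mathbf U\times\Ob'$ is \'etale at $y$, and there $\mu_\Ob$ is the pullback of $J(x_2)\,dx_2\,du\,d\mu_{\Ob'}$. Here $J(e)$ is the absolute value of the Pfaffian in (2), divided by the Jacobian of $a\mapsto[a,e]$ on $[e,\s(-2)]$. By $\mathbf U$-equivariance the same holds at every point of $\Ob^\circ(F)$.

The function $J$ is continuous and positive on $\s(2)\setminus\{0\}$, and homogeneous of degree $d-\dim\s(2)$. The finite fibres of $\beta$ on $\Ob^\circ$ have bounded size, and $\Ob(F)\setminus\Ob^\circ(F)$ has measure zero. The inequality follows.
\end{proof}

\subsection{Iterating the reduction}
For $x\in\g$ define $x^{(i)}\in\s_i$ recursively. If $i$ is initial, it is the $\s_i$-component of $x$. If $j$ is a child of $i$, then $x^{(j)}$ is the $\s_j$-component of $\rho_i(x^{(i)})$. Let $\pr_i$ be the projection of $\s_i$ to $\g_{\theta_i}$, and put
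\[
\xi_i(x)=\pr_i\,x^{(i)} .
\]
We can write $x^{(i)}=F_i(x)/D_i(x)$, where $F_i$ is an $\mathbf S_i$-equivariant polynomial map and $D_i$ is an $\mathbf S_i$-invariant polynomial. Take $D_i=1$ for initial $i$, and $D_j=D_i\cdot\Delta_i(\pr_iF_i)$ for a child $j$ of $i$.

The unipotent radical of $P_0^-$ is generated by the groups $\mathbf U_j(F)$, and each of them fixes every $\xi_i$. The $\xi_i$ are equivariant for the centralizer of $A$. Therefore
\begin{equation}\label{equivariance}
\xi_i(\Ad(a)x)=\theta_i(a)\,\xi_i(x),\qquad \|\xi_i(\Ad(g)x)\|\asymp\|\xi_i(x)\|
\end{equation}
for $a\in A$ and for $g$ in a compact subset of $P_0^-$.

\begin{Def}
Let $I(\Ob)$ be the set of $i\in I$ such that neither $D_i$ nor $F_i$ vanishes identically on $\Ob$, and let $r(\Ob)=|I(\Ob)|$. An element $x\in\g$ is \emph{$C$-reduced} (for $\Ob$) if, for all $i\in I(\Ob)$, the element $x^{(i)}$ is defined and $0<\|x^{(i)}\|\le C\|\xi_i(x)\|$.
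\end{Def}

The set $I(\Ob)$ contains the ancestors of its members, and it can only grow when $\Ob$ is replaced by an orbit whose closure contains it. In Proposition \ref{step}, $I(\Ob)$ consists of the given node together with $I(\Ob')$. Hence a spherical orbit satisfies
\begin{equation}\label{dimension}
\dim\Ob=2\sum_{i\in I(\Ob)}d_i .
\end{equation}
Applying Lemma \ref{lipschitz} down the forest, we get for $C$-reduced $x,x'$ and $i\in I(\Ob)$
\begin{equation}\label{lip2}
\|\xi_i(x)-\xi_i(x')\|\lesssim\|x-x'\|,\qquad \|\xi_j(x)\|\lesssim\|\xi_i(x)\|\quad(j\in I(\Ob)\text{ a child of }i).
\end{equation}

\begin{Pro}\label{volumes}
Let $\Ob$ be spherical. Fix $C$ and a lattice $L\subset\g$. The products below are over $i\in I(\Ob)$.
\begin{enumerate}
\item For all $T_i>0$, the set of $C$-reduced $x$ with $\|\xi_i(x)\|\le T_i$ for all $i$ has $\mu_\Ob$-measure $\lesssim\prod T_i^{d_i}$.
\item For every $C$-reduced $x$ we have $\mu_\Ob(x+L)\lesssim\prod\max(1,\|\xi_i(x)\|)^{-d_i}$.
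\end{enumerate}
\end{Pro}

\begin{proof}
We use induction on $\dim\g$. The orbit, its measure and the conditions on $x$ are products over the isotropic simple ideals, and $L$ lies in a product of lattices. So we may assume that $\g=\s$ is simple and $\Ob\ne\{0\}$. If $x$ is $C$-reduced for $\Ob$, then $\rho(x)$ is $C$-reduced for $\Ob'$.

(1) Let $T$ be the bound at the initial node. By Lemma \ref{lipschitz}, $\beta$ maps our set into the product of the ball $\|x_2\|\le T$, a fixed compact subset of $\mathbf U(F)$, and the corresponding set for $\Ob'$. Since $d>0$, the integral of $\|x_2\|^{d-\dim\s(2)}$ over the ball is $\lesssim T^d$. Apply Proposition \ref{step} and the inductive hypothesis.

(2) If $\|x_2\|$ is bounded, then so are $x$ and all $\xi_i(x)$, and the claim follows because $\mu_\Ob$ is finite on bounded sets. Let $\|x_2\|$ be large. By Lemma \ref{lipschitz}, $\beta(x+L)$ lies in the product of a ball of bounded radius around $x_2$, a ball of radius $\lesssim\|x_2\|^{-1}$ around $u(x)$, and $\rho(x)+L'$ for a fixed lattice $L'$. Since $\dim\s(2)+\dim\mathbf U=2d$, Proposition \ref{step} gives
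\[
\mu_\Ob(x+L)\lesssim\|x_2\|^{-d}\,\mu_{\Ob'}(\rho(x)+L').
\]
Apply the inductive hypothesis.
\end{proof}

\section{Upper bounds: from coordinates to classes}\label{upper}

\subsection{General position}
The norms $\|\xi_i\|$ are not $K_0$-invariant. They are, however, nearly constant on most of each $K_0$-orbit. We give $K_0$ its Haar probability measure and abbreviate $\Ad(k)x$ to $kx$.

\begin{Lem}\label{generic}
There are a constant $C$ and $K_0$-invariant functions $t_i:\Ob(F)\to\mathbb R_{>0}$, $i\in I(\Ob)$, with the following property. For each $x\in\Ob(F)$, the set of $k\in K_0$ for which $kx$ is $C$-reduced and
\[
C^{-1}t_i(x)\le\|\xi_i(kx)\|\le C\,t_i(x)\qquad(i\in I(\Ob))
\]
has measure at least $2/3$. If $x,x'\in\Ob(F)$ lie in the same class, then
\[
\max(1,t_i(x))\asymp\max(1,t_i(x')).
\]
\end{Lem}

\begin{proof}
Let $V$ be a finite dimensional space of regular functions on the connected group $\mathbf G$. For each $\epsilon>0$ there is $c>0$ such that every $\phi\in V$ satisfies $|\phi|\ge c\sup_{K_0}|\phi|$ outside a subset of $K_0$ of measure $\epsilon$. For a single $\phi\ne0$ this holds because its zero set has measure zero. The set $\{|\phi|<c\}$ is locally constant as a function of $\phi$, so compactness of the unit sphere of $V$ makes $c$ uniform.

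As $x$ varies, the functions $k\mapsto D_i(kx)$ and the coordinates of $k\mapsto F_i(kx)$ lie in one such space $V$. For $i\in I(\Ob)$ neither $D_i(kx)$ nor $F_i(kx)$ vanishes identically, because $K_0x$ is Zariski dense in $\Ob$.

The common kernel of the maps $\pr_i\circ\Ad(s)$, for $s\in K_0\cap\mathbf S_i(F)$, is a proper ideal of $\s_i$ and hence zero. Finitely many of these maps already have no common kernel. By the equivariance of $F_i$,
\[
\sup_{k\in K_0}\|F_i(kx)\|\asymp\sup_{k\in K_0}\|\pr_iF_i(kx)\| .
\]
Define $t_i(x)$ as the right hand side divided by $\sup_{k\in K_0}|D_i(kx)|$. The first assertion follows by taking $\epsilon$ small.

For the second, we may assume that $x-x'\in L$. Choose $k$ which has the stated property for both points. Then $kx-kx'\in L$, so $\|\xi_i(kx)-\xi_i(kx')\|$ is bounded by \eqref{lip2}.
\end{proof}

\subsection{The reciprocal estimates}
Let $\Lambda_I$ be the set of maps $\la:I\to\mathbb Z_{\ge0}$ such that $\la_j\le\la_i$ whenever $j$ is a child of $i$. When $I$ is a chain these are ordinary partitions. Put
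\[
W(\la)=q^{\sum_i d_i\la_i},\qquad \|\la\|=\max_i\la_i ,
\]
with $\|\la\|=0$ if $I$ is empty.

\begin{Pro}\label{reciprocal}
Let $\Ob$ be spherical. To each class $\CC$ which meets $\Ob(F)$ one can attach $\la(\CC)\in\Lambda_I$, supported on $I(\Ob)$, so that for $x\in\CC$ and $\la\in\Lambda_I$
\[
\max(1,\|x\|)\asymp q^{\|\la(\CC)\|},\qquad
\mu_\Ob(x+L)\lesssim\frac1{W(\la(\CC))},\qquad
\sum_{\la(\CC)=\la}\mu_\Ob(\CC)\lesssim W(\la).
\]
In particular $\sum_{\la(\CC)=\la}v_\Ob(\CC)\lesssim1$.
\end{Pro}

\begin{proof}
Choose $x\in\CC\cap\Ob(F)$. Replacing it by a $K_0$-conjugate, we may assume that $k=1$ has the property in Lemma \ref{generic}. By \eqref{lip2} we have $t_j(x)\lesssim t_i(x)$ for a child $j$ of $i$. So there is $\la(\CC)\in\Lambda_I$, supported on $I(\Ob)$, with
\[
q^{\la_i(\CC)}\asymp\max(1,t_i(x))\qquad(i\in I(\Ob)).
\]
The norm of $x$ is comparable to the largest $t_i(x)$ over the initial nodes of $I(\Ob)$, which gives the first estimate. The second is Proposition \ref{volumes}(2). Neither depends on the choice of $x$ in $\CC$.

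For the third, let $R_\la$ be the set of $C$-reduced elements with $\|\xi_i\|\le C'q^{\la_i}$ for all $i\in I(\Ob)$. By Lemma \ref{generic} we can choose $C'$ so that, whenever $\la(\CC)=\la$ and $y\in\CC\cap\Ob(F)$, the set $\{k\mid ky\in R_\la\}$ has measure at least $2/3$. Both $\CC$ and $\mu_\Ob$ are $K_0$-invariant, so integrating over $y$ gives
\[
\tfrac23\,\mu_\Ob(\CC)\le\mu_\Ob(\CC\cap R_\la).
\]
Distinct classes are disjoint, and $\mu_\Ob(R_\la)\lesssim W(\la)$ by Proposition \ref{volumes}(1).
\end{proof}

\section{From nilpotent orbits to the branching law}\label{passage}

\subsection{Producing constituents}\label{lower}
The coefficients $c_\Oc$ may have both signs. To avoid cancellation we use cosets which meet only one orbit of $\Sigma(\pi)$.

Let $\Oc$ be maximal in $\Sigma(\pi)$ and let $Y\subset\Oc$ be compact. For an integer $j$, a point $y\in Y$ and $a\in G$ with $\|\Ad(a)^{\pm1}\|\lesssim q^j$, put
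\[
x(a,y)=\varpi^{-2j}\Ad(a)y .
\]

\begin{Lem}\label{test}
We have $c_\Oc>0$. Let $j$ be large.
\begin{enumerate}
\item If the points $x(a,y)$ meet $n$ distinct classes, then $n_{3j+O(1)}(\pi)\gtrsim n$.
\item If $x(a,y)$ and $x(a',y')$ lie in the same class, then $\Ad(ka)y=\Ad(a')y''$ for some $k\in K_0$ and some $y''\in\Oc$ with $\|y''-y'\|\lesssim q^{-j}$.
\end{enumerate}
\end{Lem}

\begin{proof}
The map $\varpi^{-2j}\Ad(a)$ preserves every rational nilpotent orbit. The preimage of $x(a,y)+L$ under it lies in a ball of radius $\lesssim q^{-j}$ around $y$. This gives (2).

By maximality, $Y$ is disjoint from the closures of the other members of $\Sigma(\pi)$. So for large $j$ the coset $x(a,y)+L$ meets $\Oc$ and no other member. By Claim \ref{formula}, the corresponding $M(\Omega)$ is $c_\Oc$ times a positive number. Hence $c_\Oc>0$ and $M(\Omega)>0$. Since $\|x(a,y)\|\lesssim q^{3j}$, Claim \ref{linked} gives (1).
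\end{proof}

\begin{Pro}\label{polylower}
If $\Oc\subset\Ob(F)$ is maximal in $\Sigma(\pi)$, then $n_\ell(\pi)\gtrsim\ell^{\,r(\Ob)}$ for large $\ell$.
\end{Pro}

\begin{proof}
By Lemma \ref{generic} there is $y\in\Oc$ at which all $\xi_i$, $i\in I(\Ob)$, are defined and nonzero. Choose a neighbourhood $B$ of $y$ in $\g$ on which their norms are constant. We may assume that $K_0\subset P_0^-N$, so that each $k\in K_0$ is a product $gn$ with $g\in P_0^-$ and $n\in N$ in fixed compact sets.

Consider those $a\in A$ for which $|\alpha(a)|$ is so large, for every simple root $\alpha$, that $\Ad(a^{-1}na)y\in B$ for all these $n$. Suppose that $x(a,y)$ and $x(a',y)$ lie in the same class. By Lemma \ref{test}(2),
\[
\Ad(a')y''=\Ad(g)\Ad(a)\Ad(a^{-1}na)y
\]
with $y''\in B$. Then \eqref{equivariance} gives $|\theta_i(a')|\asymp|\theta_i(a)|$ for all $i\in I(\Ob)$.

The $\theta_i$ are linearly independent, and the valuations of our elements $a$ fill the lattice points of a translate of the Weyl chamber. So under the constraint $\|\Ad(a)^{\pm1}\|\lesssim q^j$ the vector $(|\theta_i(a)|)_{i\in I(\Ob)}$ takes $\gtrsim j^{r(\Ob)}$ values. Boundedly many of them correspond to any one class. Apply Lemma \ref{test}(1).
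\end{proof}

\begin{Pro}\label{explower}
If a maximal member $\Oc$ of $\Sigma(\pi)$ has height $h\ge4$, then $n_\ell(\pi)\gtrsim q^{\ell/3h}$ for large $\ell$.
\end{Pro}

\begin{proof}
Complete $e\in\Oc$ to an $\mathfrak{sl}_2$-triple with nilnegative element $f$. Let $\gamma$ be the associated cocharacter and $\g=\bigoplus_{|k|\le h}\g(k)$ the associated grading. Let $N_e=\exp\g(>0)$, and let $P_e^-$ be the parabolic subgroup with Lie algebra $\g(\le0)$. The centralizer of $e$ is the product of a subgroup of $N_e$ and the centralizer $Q\subset P_e^-$ of the triple, and
\[
\Ad(N_e)e=e+\g(\ge3).
\]
On this affine space define
\[
\phi(e+v)=\begin{cases}\kappa\bigl((\ad f)^{h}v_h,\,v_h\bigr)& h\text{ even},\\[2pt] \kappa\bigl((\ad f)^{h-1}v_h,\,v_{h-2}\bigr)& h\text{ odd}.\end{cases}
\]
In the odd case $h-2\ge3$, so the formula makes sense. By $\mathfrak{sl}_2$-theory $\phi$ is a nonzero quadratic form in $v$, and it is $Q$-invariant. It therefore extends to a well defined $P_e^-$-invariant analytic function on the open subset $\Ad(P_e^-N_e)e$ of $\Oc$. Choose a compact open subset $Y$ of this set around a point where $d\phi\ne0$. Then $\phi$ is Lipschitz on $Y$, and $\phi(Y)$ contains a ball of $F$.

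We may assume that $K_0\subset P_e^-N_e$. Take $a=\gamma(\varpi^{-i})$ and $j=hi$, with $i$ large. Suppose that $x(a,y)$ and $x(a,y')$ lie in the same class. Write the element $k$ of Lemma \ref{test}(2) as $gn$ with $g\in P_e^-$ and $n\in N_e$. Then
\[
y''=\Ad(a^{-1}ga)\Ad(a^{-1}na)y .
\]
Here $a^{-1}ga\in P_e^-$, and $a^{-1}na$ lies within $O(q^{-i})$ of the identity. Thus
\[
|\phi(y')-\phi(y)|\lesssim q^{-i}.
\]
It follows that the points $x(a,y)$, $y\in Y$, meet $\gtrsim q^i$ classes. Apply Lemma \ref{test}(1).
\end{proof}

\subsection{The dichotomy}
Let $r(\pi)$ be the largest value of $r(\Ob)$ over the geometric orbits that contain a member of $\Sigma(\pi)$.

\begin{The}\label{main}
Let $G$ be the group of $F$-points of a connected reductive group over a finite extension $F$ of $\mathbb Q_p$. Let $K\subset G$ be a compact open subgroup and $\pi$ a nonzero smooth representation of $G$ of finite length.
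\begin{enumerate}
\item Suppose that $(\ad x)^4=0$ on the wave front set of $\pi$. Then the multiplicities in $\pi|_K$ are bounded, and for large $\ell$
\[
n_\ell(\pi)\asymp\dim\HH_\ell(\pi)\asymp\ell^{\,r(\pi)} .
\]
There is a map $\tau\mapsto\la(\tau)$ from the set of irreducible constituents of $\pi|_K$ to $\Lambda_I$, with fibres of bounded size, such that
\[
\mathrm{level}(\tau)=\max_i\la_i(\tau)+O(1),\qquad \dim\tau\asymp q^{\sum_id_i\la_i(\tau)} .
\]
\item Otherwise $n_\ell(\pi)\gtrsim q^{\epsilon\ell}$ for some $\epsilon>0$ and all large $\ell$.
\end{enumerate}
\end{The}

\begin{proof}
Every member of $\Sigma(\pi)$ lies below a maximal one, and neither the height nor $r(\Ob)$ decreases on passing to a larger orbit. So (2) follows from Proposition \ref{explower}, and the bound $n_\ell(\pi)\gtrsim\ell^{r(\pi)}$ follows from Proposition \ref{polylower}.

Under the assumption of (1), all the orbits in \eqref{square} are spherical. Let $\tau$ be a constituent, let $\Omega$ be linked to it, and let $\CC=\Ad(K_0)(x+L)$ be the class containing $\Omega$. Claim \ref{linked}, \eqref{square} and Proposition \ref{reciprocal} give
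\[
1\le m(\tau)^2\lesssim M(\Omega)^2\lesssim\sum_\Ob v_\Ob(\CC)\lesssim1 .
\]
So the multiplicities are bounded, and $v_\Ob(\CC)\gtrsim1$ for some $\Ob$. Choose such an orbit, and let $\la(\tau)$ be the label $\la(\CC)$ attached to it.

For given $\Ob$ and $\la$, the last assertion of Proposition \ref{reciprocal} allows only boundedly many classes with $v_\Ob(\CC)\gtrsim1$. Hence the fibres of $\tau\mapsto\la(\tau)$ are bounded. The formula for the level follows from Claim \ref{linked} and the first estimate of that proposition.

We have $\mu_\Ob(\CC)\lesssim W(\la)$ and $\mu_\Ob(x+L)\lesssim W(\la)^{-1}$, while the product of the two volumes is $\gtrsim1$. Both bounds are therefore attained up to constants, and
\[
(\dim\tau)^2\asymp|\Omega|\asymp\frac{\mu_\Ob(\CC)}{\mu_\Ob(x+L)}\asymp W(\la)^2 .
\]

Finally, each $\la(\tau)$ is supported on one of the sets $I(\Ob)$. So $\lesssim\ell^{r(\pi)}$ labels occur in level at most $\ell$. As $\dim\HH_\ell(\pi)$ is the sum of $m(\tau)^2$ over these levels, we get $n_\ell(\pi)\le\dim\HH_\ell(\pi)\lesssim\ell^{r(\pi)}$.
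\end{proof}

\begin{Cor}\label{zeta}
The series $\sum_\tau m(\tau)(\dim\tau)^{-s}$ converges for every $s>0$ if and only if $\pi$ is of Grassmann type.
\end{Cor}

\begin{proof}
In case (1) the series is dominated by a multiple of $\sum_\la W(\la)^{-s}$. In case (2) there are $\gtrsim q^{\epsilon\ell}$ constituents of dimension at most $[K:K_\ell]\lesssim q^{\ell\dim G}$, so it diverges for small $s$.
\end{proof}

\section{Flag varieties, the general linear group and open problems}\label{applications}

\subsection{Flag varieties}
Let $P\subset G$ be a parabolic subgroup with nilradical $\nn$, and let $\pi=C^\infty(G/P)$. The measure $\mu_\pi$ is the average of the Haar measures of the conjugates of $\nn$. So $\Sigma(\pi)$ consists of the rational orbits that meet $\nn$ in an open set \cite{Ho1,MW}, and all of them lie in the Richardson orbit $\Ob_P$. Also, $\dim\HH_\ell(\pi)$ is the number of $K$-orbits on pairs of points of $K_\ell\backslash G/P$. Theorem \ref{main} gives the following.

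\begin{Cor}\label{flags}
If $(\ad x)^4=0$ for all $x\in\nn$, then $C^\infty(G/P)$ has bounded multiplicities, and the number of $K$-orbits on $(K_\ell\backslash G/P)^2$ is $\asymp\ell^{\,r(\Ob_P)}$. Otherwise this number grows exponentially in $\ell$.
\end{Cor}

For $\GL_n$ the forest is a chain, with $d_i=n-2i+1$. The Richardson orbit of the Grassmannian of $m$-planes, $m\le n/2$, has square zero and dimension $2m(n-m)$. So \eqref{dimension} gives $I(\Ob_P)=\{1,\dots,m\}$. We recover partitions with at most $m$ parts, and dimensions of order $q^{\sum(n-2i+1)\la_i}$. This agrees with the leading term of the exact formula quoted in \cite[\S6.2]{BO2}.

For $\mathrm{Sp}_{2n}$ the forest is again a chain, with $d_i=n-i+1$. The Richardson orbit of the Lagrangian Grassmannian has square zero and dimension $n(n+1)$. So the labels are partitions with at most $n$ parts, and the dimensions have order $q^{\sum(n-i+1)\la_i}$.

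\subsection{Bounded multiplicities for $\GL_n$}
A nilpotent matrix whose largest Jordan block has size $a$ has height $2a-2$. Thus, for $\GL_n$, Grassmann type means that $x^2=0$ on the wave front set.

\begin{The}\label{gln}
A nonzero smooth representation of $\GL_n(F)$ of finite length has bounded multiplicities on $\GL_n(\OO)$ if and only if it is of Grassmann type.
\end{The}

\begin{proof}
One direction is in Theorem \ref{main}. Write $\Omega_x$ for the $K_0$-orbit of $x+\kk^\perp$. Call a combination $\mu$ of nilpotent orbital measures \emph{small} if
\[
|\mu(x+L)|\lesssim|\Omega_x|^{-1/2}\qquad(x\in\g).
\]
By Claims \ref{formula} and \ref{linked}, $\pi$ has bounded multiplicities exactly when $\mu_\pi$ is small. By \eqref{product} and Proposition \ref{reciprocal}, $\mu_\Ob$ is small for spherical $\Ob$.

Suppose that $\mu_\pi$ is small and that $\pi$ is not of Grassmann type. For fixed $t$ with $|t|\ge1$, the set $t(x+L)$ is a union of boundedly many cosets $x'+L$, and $|\Omega_{x'}|\asymp|\Omega_x|$ by \eqref{size}. So the dilate $B\mapsto\mu_\pi(tB)$ is small too. Use finitely many values of $|t|$, the homogeneity \eqref{homog} and a Vandermonde determinant. We find that $\sum_{\dim\Oc=D}c_\Oc\mu_\Oc$ is small for each $D$.

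Take for $D$ the largest dimension of a nonspherical member of $\Sigma(\pi)$. The nonspherical members of this dimension are maximal in $\Sigma(\pi)$, so their coefficients are positive by Lemma \ref{test}. After subtracting the spherical terms, we see that $\mu_\Oc$ is small for some orbit $\Oc$ whose largest Jordan block has size $a\ge3$. This measure is proportional to the germ of $C^\infty(G/P)$, for a parabolic subgroup $P$ with $a$ blocks \cite{Ho1}. Hence $C^\infty(G/P)$ has bounded multiplicities.

Let $V_1\subset V_2\subset\OO^n$ be the first two steps of the flag fixed by $P$. A point of $\mathbb P^{n-1}(\OO/\varpi^\ell)$ has images modulo $V_1$ and modulo $V_2$, with valuations $0\le u_1\le u_2\le\ell$. These numbers are $P(\OO)$-invariant, and every such pair occurs. Therefore
\[
\dim\Hom_{\GL_n(\OO)}\bigl(\mathbb C[\mathbb P^{n-1}(\OO/\varpi^\ell)],\,C^\infty(G/P)\bigr)\ge\binom{\ell+2}{2}.
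\]
The first of these representations has length $\ell+1$ \cite{BO1}. One of its constituents thus has multiplicity at least $(\ell+2)/2$ in the second, which is a contradiction for large $\ell$.
\end{proof}

The wave front sets of irreducible representations of $\GL_n(F)$ are computed from their Zelevinsky multisegments in \cite[II.2]{MW}. Consequently, for $n\ge2$, the irreducible representations with bounded multiplicities are exactly the following: the subquotients of representations induced from a character of a maximal parabolic subgroup, and the representations $Z(\Delta)$ attached to a single segment $\Delta$ of supercuspidal representations of $\GL_2(F)$.

\subsection{Further questions}
Our bound on the multiplicities is not explicit.

\begin{Prob}
Is every irreducible representation of $\GL_n(F)$ of Grassmann type multiplicity free on $\GL_n(\OO)$?
\end{Prob}

For other groups we have not shown that bounded multiplicities force Grassmann type. The answer may depend on the rational form of the orbit.

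\begin{Prob}
Determine the rational nilpotent orbits $\Oc$ for which $\mu_\Oc$ is small, in the sense of the proof of Theorem \ref{gln}.
\end{Prob}

The exponent in Proposition \ref{explower} comes from a single invariant, and we do not expect it to be optimal.

\begin{Prob}
Find the exponential growth rate of $n_\ell(\pi)$ in terms of the wave front set.
\end{Prob}

Finally, the orbit method \eqref{kirillov} is not available at all levels in positive characteristic.

\begin{Prob}
Prove Theorem \ref{main} over local function fields.
\end{Prob}

\end{document}
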